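\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath,a4wide}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Wh}{\operatorname{Wh}}
\newcommand{\JL}{\operatorname{JL}}
\newcommand{\LJ}{\operatorname{LJ}}
\newcommand{\RSK}{\mathcal{RSK}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\la}{\mathfrak{l}}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}

\title[Whittaker models for $\GL_n(D)$]{Ladders, Whittaker models and wave-front sets
for the general linear group over a $p$-adic division algebra}
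\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the wave-front set of every irreducible representation of $\GL_n(D)$,
where $D$ is a $p$-adic division algebra. It is the closure of a single nilpotent orbit,
which is obtained from the Langlands data by the Robinson--Schensted--Knuth correspondence.
We also classify the irreducible representations that have a Whittaker model,
and those for which it is unique. This answers two questions of D.~Prasad.

The proof regards ladder representations as the minors of a matrix.
Taking Whittaker dimensions turns it into a totally nonnegative Toeplitz matrix.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The Whittaker theory of the general linear group over a $p$-adic field $F$ is governed by multisegments.
An irreducible representation of $\GL_n(F)$ has at most one Whittaker model \cite{GK}.
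Zelevinsky showed that it has one exactly when all the segments in his parameter have length one,
and he attached a unique degenerate model to every irreducible representation \cite{Zel80}.
M\oe glin and Waldspurger deduced that the wave-front set is the closure of a single nilpotent orbit,
determined by the lengths of the segments \cite{MW87}.

Let now $D$ be a central division algebra of dimension $d^2$ over $F$, and let $G_n=\GL_n(D)$.
The classification by multisegments extends to $G_n$ \cite{Tad,MS13}, but the Whittaker theory is different.
Write $\Wh(\pi)$ for the coinvariants of $\pi$ with respect to a non-degenerate character
of the upper unitriangular group, and call $\pi$ \emph{generic} if $\Wh(\pi)\ne0$.
For $n=1$ we have $\Wh(\pi)=\pi$, so uniqueness fails.
For $n=2$, both constituents of a reducible principal series can be generic \cite{PR}.
Prasad asked which irreducible representations of $G_n$ are generic, and which of them have a unique model
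\cite[Question 4 and the question preceding it]{Pra25}.
(He calls these models degenerate; the group $G_n$ is not quasi-split when $d>1$.)

In this paper we answer both questions and determine all wave-front sets.

The answer involves one integer for each cuspidal representation $\rho$.
The Jacquet--Langlands transfer of $\rho$ is an essentially square-integrable representation,
whose segment has length $s(\rho)$ dividing $d$. We set
\[
f(\rho)=d/s(\rho).
\]
Every irreducible representation of $G_n$ can be written in the form
\begin{equation}\label{eq: Z}
\pi=Z((\m_1)_{\rho_1})\times\dots\times Z((\m_l)_{\rho_l}),
\end{equation}
where the $\m_i$ are multisegments and the $\rho_i$ are cuspidal representations of groups $G_{r_i}$
that lie on distinct cuspidal lines (see \S\ref{sec: basics}). Put $f_i=f(\rho_i)$.
Cut each segment of $\m_i$ into consecutive pieces of length $f_i$, allowing the last piece to be shorter.
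Define a partition $\lambda(\pi)$ of $n$ by
\[
\lambda(\pi)_k=\sum_{i=1}^l r_i\cdot(\text{total length of the $k$-th pieces of the segments of }\m_i).
\]

\begin{theorem}\label{thm: Z}
Let $\pi$ be as in \eqref{eq: Z}.
\begin{enumerate}
\item The wave-front set of $\pi$ is the closure of the nilpotent orbit of Jordan type $\lambda(\pi)$.
\item The degenerate Whittaker space of $\pi$ of type $\lambda(\pi)$ is one-dimensional if and only if,
for all $i$, the length of every segment of $\m_i$ is divisible by $f_i$.
\item $\pi$ is generic if and only if, for all $i$, every segment of $\m_i$ has length at most $f_i$.
\item $\dim\Wh(\pi)=1$ if and only if, for all $i$, every segment of $\m_i$ has length exactly $f_i$.
\end{enumerate}
\end{theorem}

In the work of Gurevich and Lapid \cite{GL}, ladders replace segments as the building blocks.
They break an arbitrary multisegment into ladders by a version of the Robinson--Schensted--Knuth (RSK) correspondence.
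They also regard the Grothendieck ring as the coordinate ring of a matrix, whose minors are the ladder representations
by the determinantal formula of \cite{LM}. We use both their correspondence and this formula.

The first one expresses the answer in terms of the Langlands classification.
For a multisegment $\m$ and integers $i\le j$, let $\m_{i,j}$ consist of the segments $[a,b]$ of $\m$ with $a\le j$ and $b\ge i$.
For $h\ge0$, let $t_h(\m)$ be the total number of boxes to the right of the $h$-th column
in the RSK shapes of the multisegments $\m_{i,i+h}$, $i\in\Z$.

\begin{theorem}\label{thm: L}
Let $\pi=L((\m_1)_{\rho_1})\times\dots\times L((\m_l)_{\rho_l})$, with $\rho_i$, $r_i$, $f_i$ as above. Then
\[
\lambda(\pi)_k=\sum_{i=1}^lr_i\big(t_{(k-1)f_i}(\m_i)-t_{kf_i}(\m_i)\big).
\]
The representation $\pi$ is generic if and only if no $\m_i$ contains segments $[a_0,b_0],\dots,[a_{f_i},b_{f_i}]$ with
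\[
a_0<\dots<a_{f_i},\qquad b_0<\dots<b_{f_i},\qquad a_{f_i}\le b_0+f_i.
\]
In that case, $\dim\Wh(\pi)=1$ if and only if $t_0(\m_i)=f_i\,t_{f_i-1}(\m_i)$ for all $i$.
\end{theorem}

Thus, genericity can be tested on the ladders contained in the Langlands data.
For $D=F$ the condition says that no two segments are linked, which is the criterion of \cite[Theorem 9.7]{Zel80}.

The determinantal formula supplies the main step of the proof. Consider the series
\[
W_\rho(t)=1+\sum_{k\ge1}\dim\Wh(Z([1,k]_\rho))\,t^k.
\]
For $D=F$ it equals $1+t$. In general, each minor of the Toeplitz matrix of its coefficients is zero or the dimension
of the Whittaker space of a product of ladder representations. The theory of totally positive sequences then leads to the following.

\begin{theorem}\label{thm: W}
Let $\rho$ be cuspidal and $f=f(\rho)$. There are positive real numbers $\alpha_1,\dots,\alpha_f$ with product $1$ such that
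\[
W_\rho(t)=(1+\alpha_1t)\cdots(1+\alpha_ft).
\]
Moreover, $W_\rho(t)=t^fW_\rho(1/t)$.
\end{theorem}

The dimensions of all degenerate Whittaker spaces of $Z(\m_\rho)$ are values at $(\alpha_1,\dots,\alpha_f)$
of polynomials with nonnegative coefficients (Theorem \ref{thm: formula}).
The positivity of the $\alpha_i$'s excludes cancellation, and this gives the non-vanishing statements in Theorem \ref{thm: Z}.

Let us recall what was known.
The relation between degenerate Whittaker models and character expansions is due to \cite{MW87,Var}.
The behavior of character expansions under the Jacquet--Langlands correspondence was found by Prasad \cite{Pra00}
and by Henniart and Vign\'eras \cite{HV}.
Cai used this comparison to obtain unique models for a family of Speh representations of $G_n$ \cite{Cai},
and our computation of the degree and the leading coefficient of $W_\rho$ is an argument of the same kind.
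Upper bounds for wave-front sets are studied in \cite{HLLS}.
For $\GL_2(D)$, the Whittaker spaces of Speh representations were computed in the quaternionic case and in depth zero in \cite{NS}.
The comparison with the split group identifies a wave-front set directly when the top orbit on the split side has a counterpart over $D$.
Otherwise one has to show that a lower coefficient of a character expansion is nonzero, and it is here that we use ladders.
For covering groups of $\GL_n(F)$, where uniqueness also fails, wave-front sets are treated in \cite{GWZ}.

For cuspidal $\rho$, we find that the Whittaker model is unique exactly when $s(\rho)=d$.
This condition is unrelated to the depth of $\rho$, contrary to a suggestion in \cite{Pra25} (see \S\ref{sec: cusp}).
We compute $W_\rho$ in depth zero, and we express it through $\dim\Wh(\rho)$ when $d\le3$.
We do not have a formula for its middle coefficients in general. None is needed for the theorems above.

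\section{Multisegments and ladders}

\subsection{Multisegments}
A \emph{segment} is a nonempty interval $\Delta=[a,b]$ of integers. We write $b(\Delta)=a$, $e(\Delta)=b$ and $|\Delta|=b-a+1$.
The notation $\Delta\ll\Delta'$ means that $b(\Delta)<b(\Delta')$ and $e(\Delta)<e(\Delta')$.
A \emph{multisegment} is a finite formal sum $\m=\sum_{p\in I}\Delta_p$ of segments. We put $\ell(\m)=|I|$.
We call $\m$ a \emph{ladder} if its segments form a chain for $\ll$.

Let $\mu(\m)$ be the partition whose $j$-th part is the number of segments of $\m$ of length at least $j$.
Partitions are compared in the dominance order, in which $(n)$ is the largest partition of $n$.
The conjugate of $\lambda$ is denoted by $\lambda^t$.

\subsection{The RSK correspondence}\label{sec: RSK}
We follow \cite[\S2.3]{GL}. Group the segments of $\m\ne0$ according to the length of the longest chain
$\Delta\ll\Delta'\ll\cdots$ in $\m$ that starts with the given segment $\Delta$.
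Each group is nested, say $[a_1,b_1]\supseteq\dots\supseteq[a_k,b_k]$.
Let it contribute $[a_k,b_1]$ to a multisegment $\la_1$, and $[a_1,b_2]+\dots+[a_{k-1},b_k]$ to a multisegment $\m'$.
Then $\la_1$ is a ladder. Repeating the procedure with $\m'$, we obtain a sequence of ladders
\[
\RSK(\m)=(\la_1,\la_2,\dots).
\]
The partition $(\ell(\la_1),\ell(\la_2),\dots)$ is the \emph{RSK shape} of $\m$.

By Greene's theorem \cite{Gre}, $\ell(\la_1)+\dots+\ell(\la_k)$ is the largest number of segments in a sub-multisegment of $\m$
that is a sum of at most $k$ ladders. (The passage to the usual conventions is explained in \cite[Appendix A]{GL}.
Under it, ladders become strictly decreasing subwords.)

\subsection{The M\oe glin--Waldspurger involution}
Given $\m=\sum_{p\in I}\Delta_p$, let $V=\bigoplus_cV_c$ be the graded complex vector space
in which $V_c$ has a basis $v_{p,c}$, indexed by the $p$ such that $c\in\Delta_p$.
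Let $Av_{p,c}=v_{p,c+1}$, interpreted as $0$ when $c=e(\Delta_p)$.
By \cite{MW86}, the dual multisegment $\m^\#$ is the graded Jordan type of a generic operator $B$ of degree $-1$ that commutes with $A$.
In other words, the number of segments of $\m^\#$ containing $[i,j]$ is the rank of $B^{j-i}:V_j\to V_i$.

Knight and Zelevinsky expressed this rank as the solution of an optimization problem \cite{KZ}.
We need the following variant of their result.

\begin{proposition}\label{prop: MW}
Let $i\le j$ and $\RSK(\m_{i,j})=(\la_1,\la_2,\dots)$. The number of segments of $\m^\#$ that contain $[i,j]$ is
\[
\sum_k\max\big(0,\ell(\la_k)-(j-i)\big).
\]
Consequently, for all $h\ge0$,
\begin{equation}\label{eq: th}
t_h(\m)=\sum_{\Delta\in\m^\#}\max(0,|\Delta|-h).
\end{equation}
\end{proposition}

\begin{proof}
An operator $B$ as above is determined by the vectors $Bv_{q,b(\Delta_q)}$.
These are arbitrary vectors of degree $b(\Delta_q)-1$ killed by $A^{|\Delta_q|}$. Hence the general form of $B$ is
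\[
Bv_{q,c}=\sum_{p\,:\,\Delta_p\ll\Delta_q,\ c-1\in\Delta_p}\xi_{p,q}\,v_{p,c-1},
\]
with arbitrary scalars $\xi_{p,q}$.
The $(p,q)$ entry of $B^{j-i}:V_j\to V_i$ is therefore the sum of the products $\xi_{p_i,p_{i+1}}\cdots\xi_{p_{j-1},p_j}$ over the chains
\[
\Delta_{p_i}\ll\dots\ll\Delta_{p_j},\qquad p_i=p,\quad p_j=q,
\]
such that $c\in\Delta_{p_c}$ for $c=i,\dots,j$.

The last condition holds if and only if the whole chain lies in $\m_{i,j}$.
Indeed, a segment that meets $[i,j]$ belongs to $\m_{i,j}$. Conversely, for a chain in $\m_{i,j}$ we have
\[
b(\Delta_{p_c})\le b(\Delta_{p_j})-(j-c)\le c\le e(\Delta_{p_i})+(c-i)\le e(\Delta_{p_c}).
\]
Let $\xi$ be the square matrix, indexed by the segments of $\m_{i,j}$, with entries $\xi_{p,q}$ for $\Delta_p\ll\Delta_q$ and $0$ elsewhere.
We have shown that the matrix of $B^{j-i}:V_j\to V_i$ is a submatrix of $\xi^{j-i}$ containing all its nonzero entries.
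The two matrices thus have the same rank.

Now $\xi$ is a generic nilpotent element of the incidence algebra of a finite poset.
By the theorem of Gansner and Saks \cite{Gan,Sak}, the total size of its $k$ largest Jordan blocks is the largest size of a union of $k$ chains.
By \S\ref{sec: RSK}, the Jordan type of $\xi$ is the RSK shape of $\m_{i,j}$. This proves the first assertion.
The second follows by summing over $i$, with $j=i+h$.
\end{proof}

\subsection{The matrix of segments}\label{sec: matrix}
For a multisegment $\m$, let $Z(\m)$ and $L(\m)=Z(\m^\#)$ be the irreducible representations of a general linear group over $F$
attached to $\m$ and to the trivial character of $F^*$ by the Zelevinsky and Langlands classifications.
Their classes form a basis of a commutative ring $\cR$, whose product is normalized parabolic induction.
It is the polynomial ring in the classes $[Z(\Delta)]$ \cite{Zel80}.
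As polynomials, the elements $[Z(\m)]$ do not depend on $F$ (see \cite[Chapter 8]{CG}). We have
\begin{equation}\label{eq: ZL}
[Z(\Delta)]=\sum(-1)^{|\Delta|-k}[L(\Delta_1)]\cdots[L(\Delta_k)],
\end{equation}
where the sum is over all ways of cutting $\Delta$ into consecutive segments $\Delta_1,\dots,\Delta_k$ \cite[\S9]{Zel80}.

Consider the infinite matrix $(z_{a,b})_{a,b\in\Z}$ over $\cR$ given by
\[
z_{a,b}=\begin{cases}[Z([a,b])]&b\ge a,\\1&b=a-1,\\0&b<a-1.\end{cases}
\]
The entries equal to $1$ correspond to the dummy segments of \cite[\S5]{GL}.
For a ladder $\la=\sum_{p=1}^k[a_p,b_p]$ with $a_1>\dots>a_k$, the formula of \cite{LM} reads
\begin{equation}\label{eq: det}
[Z(\la)]=\det(z_{a_p,b_q})_{p,q=1}^k.
\end{equation}

\begin{lemma}\label{lem: minors}
Every minor of $(z_{a,b})$ is either zero or the class of a (possibly empty) product of ladder representations.
\end{lemma}

\begin{proof}
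Consider the minor with rows $a_1>\dots>a_k$ and columns $b_1>\dots>b_k$.
If $a_i\le b_i$ for all $i$, we apply \eqref{eq: det}.
Suppose that $b_i<a_i$ for some $i$. Then $z_{a_p,b_q}=0$ whenever $p\le i\le q$ and $p\ne q$.
The minor is therefore the product of $z_{a_i,b_i}\in\{0,1\}$, the minor on the first $i-1$ rows and columns,
and the minor on the last $k-i$ rows and columns. We conclude by induction on $k$.
\end{proof}

Let $e_k$ and $s_\lambda$ denote the elementary symmetric functions and the Schur functions.
Let $S_\m$ be the image of $[Z(\m)]$ under the ring homomorphism given by $[Z(\Delta)]\mapsto e_{|\Delta|}$.
The next lemma is well known.

\begin{lemma}\label{lem: schur}
We have $S_\m=s_{\mu(\m)}+\sum_{\lambda<\mu(\m)}a_\lambda s_\lambda$, with $a_\lambda\in\Z_{\ge0}$.
\end{lemma}

\begin{proof}
By \cite[Theorem 7.1]{Zel80}, the element $[Z(\m)]-\prod_{\Delta\in\m}[Z(\Delta)]$ is an integral combination of products
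$\prod_{\Delta\in\n}[Z(\Delta)]$, where $\n\ne\m$ is obtained from $\m$ by repeatedly replacing two linked segments by their union and intersection.
Each such step strictly lowers $\mu$.
Since $\prod_{\Delta\in\n}e_{|\Delta|}$ is $s_{\mu(\n)}$ plus a combination of lower Schur functions,
$S_\m$ has the required form with $a_\lambda\in\Z$.

Let $\mathbb{F}_q$ be the residue field of $F$. The invariants under the first principal congruence subgroup
give an exact functor to representations of $\GL_n(\mathbb{F}_q)$.
It commutes with parabolic induction and takes $Z(\Delta)$ to the trivial representation.
The ring of unipotent characters of the groups $\GL_n(\mathbb{F}_q)$ can be identified with the ring of symmetric functions,
so that the irreducible characters are the Schur functions and the trivial characters are the $e_k$ \cite{Zel81}.
Hence $S_\m$ is the class of a representation, and $a_\lambda\ge0$.
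\end{proof}

\section{The Whittaker polynomial}

\subsection{Basics}\label{sec: basics}
From now on $F$ is a finite extension of $\mathbb{Q}_p$, for any prime $p$.
Representations are complex, smooth and of finite length, and cuspidal representations are irreducible.
Let $\cR(D)$ be the direct sum of the Grothendieck groups of the $G_n$, $n\ge0$.
It is a commutative ring under parabolic induction, and the Jacquet functors define a coproduct on it which is a ring homomorphism.
Let $\nu$ be the absolute value of the reduced norm.
We recall some facts from \cite{DKV,Tad,MS13}.

Let $\rho$ be a cuspidal representation of $G_r$. Its Jacquet--Langlands transfer has the form
\[
\JL(\rho)=L([0,s-1]_\sigma),
\]
where $\sigma$ is a cuspidal representation of some $\GL_m(F)$ and $s=s(\rho)$ is the least positive integer such that $d\mid sm$.
Every $\sigma$ arises in this way. In particular, $s$ divides $d$. Since $sm=rd$, we have
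\[
m=rf,\qquad f=f(\rho)=d/s.
\]

Put $\rho(c)=\rho\nu^{sc}$. The \emph{cuspidal line} of $\rho$ is $\{\rho(c):c\in\Z\}$.
The irreducible representations supported on it are the $Z(\m_\rho)$, and also the $L(\m_\rho)$, as $\m$ ranges over the multisegments.
Here $Z([a,b]_\rho)$ and $L([a,b]_\rho)$ are the socle and the cosocle of $\rho(a)\times\dots\times\rho(b)$.
The coproduct of $Z([a,b]_\rho)$ is
\begin{equation}\label{eq: jacquet}
\sum_{c=a-1}^b[Z([a,c]_\rho)]\otimes[Z([c+1,b]_\rho)],
\end{equation}
and
\begin{equation}\label{eq: JL}
\JL(L([a,b]_\rho))=L([sa,sb+s-1]_\sigma).
\end{equation}
Products of irreducible representations supported on distinct lines are irreducible, and they exhaust the irreducible representations.

Finally, the Hecke algebra attached to a cuspidal line is an affine Hecke algebra of type $A$,
compatibly with parabolic induction (see \cite{Sec} and \cite[\S4]{MS14}). As a result,
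\begin{equation}\label{eq: transfer}
[Z(\m)]\mapsto[Z(\m_\rho)]\ \text{ is a ring homomorphism }\cR\to\cR(D),
\end{equation}
and it takes $[L(\m)]$ to $[L(\m_\rho)]$.

\subsection{Whittaker spaces and character expansions}
Fix a nontrivial character $\psi$ of $F$, and let $N\subseteq G_n$ be the upper unitriangular group.
Let $\beta=(\beta_1,\beta_2,\dots)$ be a sequence of nonnegative integers with sum $n$.
It divides $\{1,\dots,n\}$ into consecutive blocks. Put
\[
\psi_\beta(u)=\psi\Big(\sum_i\operatorname{Trd}u_{i,i+1}\Big),\qquad u\in N,
\]
where the sum is over the $i$ such that $i$ and $i+1$ lie in the same block.
The \emph{degenerate Whittaker space} $\Wh_\beta(\pi)$ is the space of $(N,\psi_\beta)$-coinvariants of $\pi$.
The functor $\Wh_\beta$ is exact. We write $\Wh=\Wh_{(n)}$ and $w(\pi)=\dim\Wh(\pi)$.

The nilpotent orbits $\cO_\lambda$ in $M_n(D)$ are indexed by their Jordan types $\lambda$, which are partitions of $n$,
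and their closure order is the dominance order.
Let $I_\lambda$ be the product of the trivial representations of $G_{\lambda^t_1},G_{\lambda^t_2},\dots$.
Near the identity, the character of $I_\lambda$ is a positive multiple of the Fourier transform of the invariant measure on $\cO_\lambda$.
The local character expansion of Howe and Harish-Chandra thus takes the form
\[
\Theta_\pi=\sum_\lambda c_\lambda(\pi)\,\Theta_{I_\lambda}\qquad\text{near the identity},
\]
with uniquely determined coefficients (see \cite{How,HV}).
The \emph{wave-front set} of $\pi$ is the union of the closures of the $\cO_\lambda$ for which $c_\lambda(\pi)\ne0$.

\begin{proposition}[{\cite[I.16--I.17]{MW87}, \cite{Var}; see also \cite{HV}}]\label{prop: germs}
Let $\pi$ be an irreducible representation of $G_n$.
The sets of partitions $\{\lambda:c_\lambda(\pi)\ne0\}$ and $\{\lambda:\Wh_\lambda(\pi)\ne0\}$ have the same maximal elements.
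For each maximal element $\lambda$ we have $c_\lambda(\pi)=\dim\Wh_\lambda(\pi)$.
In particular, $w(\pi)=c_{(n)}(\pi)$ is finite.
\end{proposition}

As in the split case \cite{Rod}, there is a natural isomorphism
\begin{equation}\label{eq: rodier}
\Wh(\pi_1\times\dots\times\pi_k)\cong\Wh(\pi_1)\otimes\dots\otimes\Wh(\pi_k).
\end{equation}
Indeed, $\psi_{(n)}$ is nontrivial on every simple root group, so only the open Bruhat cell contributes in the geometric lemma \cite[Theorem 5.2]{BZ}.
On functions supported in that cell, \eqref{eq: rodier} is given by the Jacquet integral.
By Fubini's theorem, these isomorphisms are compatible with induction in stages.
In particular, $w:\cR(D)\to\Z$ is a ring homomorphism.

We collect the dimensions of all degenerate Whittaker spaces in the formal series
\[
\cW(\pi)=\sum_\beta\dim\Wh_\beta(\pi)\,x_1^{\beta_1}x_2^{\beta_2}\cdots.
\]

\begin{lemma}\label{lem: hom}
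The map $\cW$ is a ring homomorphism on $\cR(D)$. If $\rho$ is a cuspidal representation of $G_r$,
then $\cW(Z(\Delta_\rho))$ is the coefficient of $t^{|\Delta|}$ in $\prod_{j\ge1}W_\rho(x_j^rt)$.
\end{lemma}

\begin{proof}
The dimension of $\Wh_\beta(\pi)$ is the value of $w\otimes w\otimes\cdots$ on the Jacquet module of $\pi$ of type $\beta$.
Since both $w$ and the iterated coproduct are ring homomorphisms, so is $\cW$.
The second assertion follows from \eqref{eq: jacquet}, because $w$ is unchanged by twisting with a character.
\end{proof}

\subsection{The degree}\label{sec: degree}
Fix $\rho$, with $r$, $\sigma$, $m$, $s$ and $f$ as in \S\ref{sec: basics}. Write $W_\rho(t)=\sum_kw_kt^k$, with $w_k=0$ for $k<0$.

\begin{lemma}\label{lem: degree}
We have $w_f=1$, and $w_k=0$ for $k>f$.
\end{lemma}

\begin{proof}
We use Badulescu's ring homomorphism $\LJ:\cR(F)\to\cR(D)$ \cite{Bad}.
On an essentially square-integrable representation of $\GL_j(F)$, it is $\JL^{-1}$ if $d\mid j$ and zero otherwise.
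The characters of $\tau$ and $\LJ(\tau)$ agree, up to a sign depending only on the rank, on regular elements with the same characteristic polynomial.

Apply $\LJ$ to the identity \eqref{eq: ZL} on the line of $\sigma$.
A term survives only if all the $|\Delta_i|$ are divisible by $s$.
By \eqref{eq: JL} and the same identity on the line of $\rho$, we get
\[
\LJ[Z([0,sk-1]_\sigma)]=\pm[Z([0,k-1]_\rho)].
\]
The same computation shows that $\LJ$ takes the trivial representation of $\GL_j(F)$ to an unramified character, up to sign, if $d\mid j$,
and to zero otherwise. Comparing character expansions, we obtain the relation of \cite{Pra00,HV},
\[
c_\lambda(\LJ(\tau))=\pm c_{\lambda^{(d)}}(\tau),
\]
where $\lambda^{(d)}$ is obtained from $\lambda$ by repeating each part $d$ times.
By Proposition \ref{prop: germs}, it follows that
\[
w_k=|c_{\kappa}(\tau)|,\qquad\tau=Z([0,sk-1]_\sigma),
\]
where $\kappa$ has $d$ parts, all equal to $rk$.

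In the split case $W_\sigma(t)=1+t$ \cite{GK,Zel80}. Hence $\cW(\tau)=e_{sk}(x_1^m,x_2^m,\dots)$ by Lemma \ref{lem: hom}.
Let $\kappa'$ have $sk$ parts, all equal to $m=rf$.
By Proposition \ref{prop: germs} for $D=F$, we have $c_{\kappa'}(\tau)=1$, and $c_\kappa(\tau)=0$ unless $\kappa\le\kappa'$.
This inequality fails for $k>f$. For $k=f$ we have $\kappa=\kappa'$.
\end{proof}

\subsection{Total positivity}

\begin{lemma}\label{lem: roots}
All zeros of $W_\rho$ are real and negative.
\end{lemma}

\begin{proof}
The composition of \eqref{eq: transfer} with $w$ is a ring homomorphism $\cR\to\Z$.
It is nonnegative on classes of representations, and it takes $z_{a,b}$ to $w_{b-a+1}$.
By Lemma \ref{lem: minors}, all minors of the Toeplitz matrix $(w_{j-i})_{i,j\in\Z}$ are nonnegative.
By Lemma \ref{lem: degree}, the sequence $(w_k)$ is finitely supported.
The theorem of Aissen, Schoenberg and Whitney \cite{ASW} states that the generating polynomial of such a sequence
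has only real nonpositive zeros. Finally, $W_\rho(0)=1$.
\end{proof}

\subsection{Symmetry}
The following argument imitates the construction of dual objects in \cite{KKK}.
It is not used in the proofs of Theorems \ref{thm: Z} and \ref{thm: L}.

\begin{lemma}\label{lem: sym}
We have $w_k=w_{f-k}$ for $0<k<f$.
\end{lemma}

\begin{proof}
Let $X=Z([k+1,f]_\rho)$, $Y=Z([1,k]_\rho)$ and $U=Z([1,f]_\rho)$.
There are an embedding $\iota:U\to Y\times X$ and a surjection $\epsilon:X\times Y\to U$. Consider the composition
\[
\phi:X\times U\xrightarrow{\ 1\times\iota\ }X\times Y\times X\xrightarrow{\ \epsilon\times1\ }U\times X.
\]
By the geometric lemma, the cuspidal representation
\[
\rho(1)\otimes\dots\otimes\rho(k)\otimes\rho(k+1)^{\otimes2}\otimes\dots\otimes\rho(f)^{\otimes2}
\]
occurs exactly $2^{f-k}$ times in the Jacquet module of each of the three terms.
Hence it does not occur in the Jacquet module of the kernel of $\epsilon\times1$, and so $\phi\ne0$.
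The representations $X\times U$ and $U\times X$ are irreducible, since the two segments are nested.
Therefore $\phi$ is an isomorphism.

Apply $\Wh$ and use \eqref{eq: rodier}. The space $\Wh(U)$ is a line by Lemma \ref{lem: degree}.
Thus $\iota$ gives a tensor $\sum_iy_i\otimes v_i\in\Wh(Y)\otimes\Wh(X)$, which can be written with $w_k$ terms,
and $\epsilon$ gives a bilinear form on $\Wh(X)\times\Wh(Y)$.
The map $\Wh(\phi)$ is the endomorphism $v\mapsto\sum_i\langle v,y_i\rangle v_i$ of $\Wh(X)$.
It is invertible, so $w_{f-k}\le w_k$. Replacing $k$ by $f-k$ gives the opposite inequality.
\end{proof}

Theorem \ref{thm: W} is the combination of Lemmas \ref{lem: degree}, \ref{lem: roots} and \ref{lem: sym}.

\section{Applications to irreducible representations}

\subsection{Dimensions}

\begin{theorem}\label{thm: formula}
Let $\rho$ be a cuspidal representation of $G_r$, and let $\alpha_1,\dots,\alpha_f$ be as in Theorem \ref{thm: W}.
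For every multisegment $\m$, the series $\cW(Z(\m_\rho))$ is obtained by evaluating $S_\m$ at the variables
\[
y_{(j-1)f+i}=\alpha_ix_j^r,\qquad 1\le i\le f,\quad j\ge1.
\]
In particular, $\dim\Wh(Z(\m_\rho))=S_\m(\alpha_1,\dots,\alpha_f)$.
\end{theorem}

\begin{proof}
Both sides are the values at $[Z(\m)]$ of ring homomorphisms defined on $\cR$. We have
\[
\sum_{k\ge0}e_k(y)\,t^k=\prod_{j\ge1}\prod_{i=1}^f(1+\alpha_ix_j^rt)=\prod_{j\ge1}W_\rho(x_j^rt).
\]
By Lemma \ref{lem: hom}, the two homomorphisms agree on the generators $[Z(\Delta)]$.
For the last assertion, take $x=(1,0,0,\dots)$.
\end{proof}

In general, the computation of $S_\m$ requires Kazhdan--Lusztig polynomials.
The RSK-standard modules of \cite{GL} give an estimate that does not.

\begin{corollary}
Let $\RSK(\m)=(\la_1,\dots,\la_k)$, and let $w_j$ be as in \S\ref{sec: degree}. Then
\[
s_{\mu(\m)}(\alpha_1,\dots,\alpha_f)\le\dim\Wh(Z(\m_\rho))\le
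\prod_{i=1}^k\det\big(w_{e(\Delta')-b(\Delta)+1}\big)_{\Delta,\Delta'\in\la_i}.
\]
The upper bound is an equality when $\m$ is a ladder.
\end{corollary}

\begin{proof}
The lower bound follows from Lemma \ref{lem: schur} and the positivity of the $\alpha_i$'s.
By \cite[Theorem 1.1]{GL}, $Z(\m)$ embeds in $Z(\la_k)\times\dots\times Z(\la_1)$.
The upper bound now follows from \eqref{eq: det} and \eqref{eq: transfer}.
\end{proof}

\subsection{Main results}

\begin{proof}[Proof of Theorem \ref{thm: Z}]
Suppose first that $\pi=Z(\m_\rho)$. Write $\mu=\mu(\m)$ and $\lambda=\lambda(\pi)$, so that
\[
\lambda_k=r(\mu_{(k-1)f+1}+\dots+\mu_{kf}).
\]
Expand $S_\m=\sum_\gamma b_\gamma y^\gamma$ into monomials.
By Lemma \ref{lem: schur}, the $b_\gamma$ are nonnegative integers and $b_\mu=1$.
Moreover, $b_\gamma\ne0$ implies that $\gamma_1+\dots+\gamma_h\le\mu_1+\dots+\mu_h$ for all $h$.
Under the substitution of Theorem \ref{thm: formula}, the monomial $y^\gamma$ becomes $\alpha^\gamma x^{\beta(\gamma)}$, where
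\[
\alpha^\gamma=\prod_{i,j}\alpha_i^{\gamma_{(j-1)f+i}}>0,\qquad
\beta(\gamma)_k=r(\gamma_{(k-1)f+1}+\dots+\gamma_{kf}).
\]
Hence
\begin{equation}\label{eq: sum}
\dim\Wh_\beta(\pi)=\sum_{\gamma\,:\,\beta(\gamma)=\beta}b_\gamma\,\alpha^\gamma
\end{equation}
is a sum of nonnegative terms. Since $\beta(\mu)=\lambda$, we conclude that
\begin{equation}\label{eq: top}
\Wh_\lambda(\pi)\ne0,\qquad\text{and}\qquad
\Wh_\beta(\pi)\ne0\implies\sum_{j\le k}\beta_j\le\sum_{j\le k}\lambda_j\ \text{ for all }k.
\end{equation}

Next, suppose that $\pi_1,\dots,\pi_l$ satisfy \eqref{eq: top} with partitions $\lambda^1,\dots,\lambda^l$.
Then $\pi_1\times\dots\times\pi_l$ satisfies it with $\lambda=\lambda^1+\dots+\lambda^l$, and
\begin{equation}\label{eq: prod}
\dim\Wh_\lambda(\pi_1\times\dots\times\pi_l)=\prod_i\dim\Wh_{\lambda^i}(\pi_i).
\end{equation}
Indeed, $\cW$ is multiplicative. If $\lambda=\sum_i\beta^i$ with $\Wh_{\beta^i}(\pi_i)\ne0$,
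then all the inequalities between partial sums are equalities, so that $\beta^i=\lambda^i$.

It follows that every irreducible $\pi$ satisfies \eqref{eq: top} with $\lambda=\lambda(\pi)$.
Part (1) now follows from Proposition \ref{prop: germs}.
Also, $\pi$ is generic if and only if $\lambda(\pi)=(n)$, that is, if and only if no segment has a second piece. This is part (3).

By \eqref{eq: prod}, it suffices to prove part (2) for $\pi=Z(\m_\rho)$.
Assume that $f$ divides the length of every segment of $\m$.
If $|\Delta|=kf$, then $\lambda(Z(\Delta_\rho))$ has $k$ parts equal to $rf$.
By Lemmas \ref{lem: hom} and \ref{lem: degree}, the corresponding degenerate Whittaker space of $Z(\Delta_\rho)$ has dimension $w_f^k=1$.
Now $\pi$ is a subquotient of the product of the $Z(\Delta_\rho)$, $\Delta\in\m$, and $\lambda$ is the sum of their partitions.
By \eqref{eq: prod}, $\dim\Wh_\lambda(\pi)\le1$. Equality holds by \eqref{eq: top}.

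Conversely, consider the sum \eqref{eq: sum} for $\beta=\lambda$.
Its index set $\Gamma$, as well as the coefficients $b_\gamma$, is invariant under permutations of the coordinates within each block $\{(k-1)f+1,\dots,kf\}$.
Therefore $\prod_{\gamma\in\Gamma}(\alpha^\gamma)^{b_\gamma}$ is a power of $\alpha_1\cdots\alpha_f=1$.
The inequality between the arithmetic and geometric means gives
\[
\dim\Wh_\lambda(\pi)\ge\sum_{\gamma\in\Gamma}b_\gamma.
\]
If the left-hand side is $1$, then $\mu$ is fixed by all these permutations.
Thus $\mu_j=\mu_{j+1}$ whenever $f\nmid j$. Since $\mu_j-\mu_{j+1}$ is the number of segments of $\m$ of length $j$, part (2) follows.

Part (4) is the conjunction of parts (2) and (3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: L}]
We have $L((\m_i)_{\rho_i})=Z((\m_i^\#)_{\rho_i})$.
By \eqref{eq: th}, the total length of the $k$-th pieces of the segments of $\m_i^\#$ is $t_{(k-1)f_i}(\m_i)-t_{kf_i}(\m_i)$.
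This gives the formula for $\lambda(\pi)$.

For the remaining assertions, drop the index $i$.
All segments of $\m^\#$ have length at most $f$ if and only if $t_f(\m)=0$.
By \S\ref{sec: RSK}, this means that no $\m_{c,c+f}$, $c\in\Z$, contains a ladder with $f+1$ segments.
A chain $[a_0,b_0]\ll\dots\ll[a_f,b_f]$ of $\m$ lies in $\m_{c,c+f}$ if and only if $a_f-f\le c\le b_0$.
Such a $c$ exists exactly when $a_f\le b_0+f$.
Finally, suppose that $t_f(\m)=0$. Then $t_{f-1}(\m)$ is the number of segments of $\m^\#$ of length $f$, while $t_0(\m)$ is the total length of $\m^\#$.
So all segments of $\m^\#$ have length $f$ if and only if $t_0(\m)=f\,t_{f-1}(\m)$.
We conclude by Theorem \ref{thm: Z}.
\end{proof}

\begin{example}
Let $\m=[4,5]+[2,4]+[3,3]+[1,2]$. Then $t_0(\m)=8$ and $t_h(\m)=0$ for $h\ge3$.
Among the $\m_{i,i+2}$, only $\m_{2,4}=\m$ contains a ladder with three segments, and
\[
\RSK(\m)=([4,5]+[3,4]+[1,2],\ [2,3]).
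\]
Hence $t_2(\m)=1$. Let $\rho$ be a cuspidal representation of $G_r$.
If $f(\rho)=2$, then $\lambda(L(\m_\rho))=(7r,r)$. If $f(\rho)\ge3$, then $L(\m_\rho)$ is generic.
\end{example}

\section{Complements and questions}

\subsection{Cuspidal representations}\label{sec: cusp}

\begin{corollary}\label{cor: cusp}
Let $\rho$ be a cuspidal representation of $G_r$.
\begin{enumerate}
\item We have $\dim\Wh(\rho)\ge f(\rho)$, with equality if and only if $W_\rho(t)=(1+t)^{f(\rho)}$.
\item The Whittaker model of $\rho$ is unique if and only if $\JL(\rho)=L([0,d-1]_\sigma)$
for a cuspidal representation $\sigma$ of $\GL_r(F)$.
\end{enumerate}
\end{corollary}

\begin{proof}
We have $\dim\Wh(\rho)=\alpha_1+\dots+\alpha_f$ and $\alpha_1\cdots\alpha_f=1$, which gives the first part.
By Theorem \ref{thm: Z}, the model is unique if and only if $f(\rho)=1$, that is, $s(\rho)=d$.
\end{proof}

By \S\ref{sec: basics}, the second case can occur only if $r$ is prime to $d$.
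For such $r$, every cuspidal representation $\sigma$ of $\GL_r(F)$, of any depth, gives rise to a cuspidal $\rho$ with a unique model.

Suppose on the other hand that $\rho$ has depth zero.
Let $K$ be the standard maximal compact subgroup of $G_r$, and let $\varpi$ be a uniformizer of $D$.
Then $\rho$ is compactly induced from a representation of $J=\langle\varpi^f\rangle K$,
whose restriction to $K$ is inflated from a cuspidal representation of the finite general linear group (see \cite{Sec,MS14}).
The double cosets $J\backslash G_r/N$ are represented by the matrices $\operatorname{diag}(\varpi^{n_1},\dots,\varpi^{n_r})$,
with $(n_i)$ taken modulo $(f,\dots,f)$.
By cuspidality, a double coset contributes to $\Wh(\rho)$ only if the corresponding conjugate of $\psi_{(r)}$
descends to a non-degenerate character of the finite unitriangular group.
This fixes the differences $n_i-n_{i+1}$ and leaves $f$ double cosets, each of which contributes one dimension.
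Thus $\dim\Wh(\rho)=f$, and Corollary \ref{cor: cusp} gives
\[
W_\rho(t)=(1+t)^f.
\]
In depth zero we therefore have $\dim\Wh(Z(\m_\rho))=S_\m(1,\dots,1)$, with $f$ arguments. In particular,
\[
\dim\Wh(Z([1,k]_\rho))=\binom fk,\qquad\dim\Wh(L([1,k]_\rho))=\binom{f+k-1}k.
\]
For $r=1$ and $k=2$, compare \cite{NS}.

\subsection{Algebras of small degree}
Let $v=\dim\Wh(\rho)$. By Theorem \ref{thm: W}, for $f=1,2,3$ the polynomial $W_\rho(t)$ is respectively
\[
1+t,\qquad1+vt+t^2,\qquad1+vt+vt^2+t^3.
\]
So for $d\le3$, Theorem \ref{thm: formula} reduces the dimensions of all degenerate Whittaker spaces
to those of the Whittaker spaces of cuspidal representations.
For instance, let $D$ be the quaternion algebra and let $\rho$ be an irreducible representation of $D^*$ of dimension $v>1$.
Then $f=2$, and \eqref{eq: ZL} gives
\[
\sum_{k\ge0}\dim\Wh(L([1,k]_\rho))\,t^k=\frac1{1-vt+t^2}.
\]

\subsection{The remaining coefficients}
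It remains to express $w_1,\dots,w_{\lfloor f/2\rfloor}$ in terms of the Langlands parameter of $\rho$.
The question in \cite{Pra25} on the growth of $w_1$ with the conductor is part of this problem, and we do not settle it here.
One would also like to describe $\Wh(\pi)$ as a representation of the diagonally embedded group $D^*$,
which stabilizes $\psi_{(n)}$. Our method only sees its dimension.

\end{document}
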